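\documentclass[a4paper,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.3cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\sL}{\mathscr L}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\f}{\mathfrak f}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
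\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ev}{ev}
\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\begin{document}

\title[Darmon points attached to cubic and sextic characters]
{Algebraicity of Darmon points attached to cubic and sextic ring class characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Darmon points are $p$-adic points on an elliptic curve $E/\Q$ which are expected to be
defined over ring class fields of a real quadratic field $F$. The algebraicity theorems in
the literature concern quadratic characters, hence fields which are abelian over $\Q$.
We treat characters $\chi$ of order $3$ and $6$. Suppose that $\chi^3$ satisfies the sign
condition of Bertolini and Darmon and that $L'(E/F,\chi^3,1)\neq0$. We prove that the logarithm of the
Darmon point attached to $\chi$ is the logarithm of a global point times the square root of a
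rational number, and that the Darmon point is non-zero exactly when $L'(E/F,\chi,1)\neq 0$. The Darmon
point is itself global as soon as one auxiliary quadratic twist has a non-zero central value.

\bigskip
Nous \'etudions les points de Darmon associ\'es \`a un caract\`ere $\chi$ d'ordre $3$ ou $6$.
Sous une hypoth\`ese portant sur $\chi^3$, nous montrons qu'ils sont des multiples
alg\'ebriques de points globaux, non nuls si et seulement si $L'(E/F,\chi,1)\neq0$. Ils sont
globaux d\`es qu'une tordue quadratique auxiliaire ne s'annule pas au centre.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{Dar} Darmon used $p$-adic integration to attach a family of local points to an
elliptic curve over $\Q$ and a real quadratic field. He conjectured that these
\emph{Stark--Heegner points}, or \emph{Darmon points}, have the main properties of Heegner
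points: they should be defined over ring class fields, obey a Shimura reciprocity law, and
detect the simple zeros of the relevant $L$-functions.

The setting is as follows. Let $E/\Q$ have conductor $N=Mp$, where $p\nmid M$ is an odd
prime, and let $a_p=\pm1$ be the $p$-th coefficient of its newform $f$. Let $F$ be a real
quadratic field, with discriminant $D$ and character $\chi_D$, in which $p$ is inert and the
prime factors of $M$ split. For $c$ prime to $DN$, let $G_c^+$ be the Galois group over $F$
of the strict ring class field of conductor $c$. Fix embeddings of $\bar\Q$ in $\C$ and
$\C_p$. The Darmon points of conductor $c$ are elements $P_Q$ of $E(F_p)\otimes\Q$ indexed by
$Q\in G_c^+$. For a primitive character $\chi$ of $G_c^+$, cutting out the field $H_\chi$, put
\[
P_\chi=\sum_{Q\in G_c^+}\chi^{-1}(Q)P_Q\in E(F_p)\otimes\Q(\chi).
\]
The conjecture predicts that $P_\chi$ comes from $E(H_\chi)\otimes\Q(\chi)$, and that
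$P_\chi\ne0$ if and only if $L'(E/F,\chi,1)\ne0$.

When $\chi$ is quadratic it corresponds to a pair of Dirichlet characters $\chi_1,\chi_2$.
Let $w_M$ be the Atkin--Lehner sign of $f$ at $M$. Under the condition $\chi_1(-M)=-w_M$,
the prediction was proved by Bertolini and Darmon \cite{BD09} and Mok \cite{Mok21} for $c=1$,
and by Longo, Martin and Hu \cite[Theorem 5.2]{LMH} for odd $c$. These proofs compare $P_\chi$
with a Heegner point, using that $H_\chi$ is abelian over $\Q$. When $\chi^2\neq1$, the field
$H_\chi$ lies in no compositum of ring class fields of imaginary quadratic fields. The
strongest result in this case is due to Darmon and Rotger \cite{DR} and to Bertolini, Seveso
and Venerucci \cite{BSV}. Under a non-vanishing hypothesis, they show that one of the two
Frobenius components of $P_\chi$ is the localization of a Selmer class. If the
Shafarevich--Tate group is finite, this component is then a combination of global points
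with $p$-adic coefficients. The algebraicity of the coefficients is left open, and so is
the other component.

In this paper we prove algebraicity for characters of order $3$ and $6$, for which
$\Gal(H_\chi/\Q)$ is $S_3$ or $S_3\times\Z/2\Z$. For such a $\chi$, let $\chi_1,\chi_2$ be the
Dirichlet characters of order at most two such that
\[
\chi^3=\chi_1\circ\Nm_{F/\Q}=\chi_2\circ\Nm_{F/\Q},\qquad \chi_1(p)=a_p,\quad\chi_2(p)=-a_p .
\]
Let $\log_E$ be the logarithm given by the Tate uniformization, extended linearly to
$\C_p$-coefficients. For $\mathbf P\in E(H_\chi)\otimes\Q$ put
$\mathbf P_\chi=\sum_{\sigma\in\Gal(H_\chi/F)}\chi^{-1}(\sigma)\,\sigma\mathbf P$.

\begin{theorem}\label{main}
Let $\chi$ be a primitive character of $G_c^+$ of order $3$ or $6$, with $c$ prime to $DN$.
Assume that
\begin{equation}\label{H}\tag{H}
L'(E,\chi_1,1)\cdot L(E,\chi_2,1)\neq0 .
\end{equation}
\begin{enumerate}
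\item There are a point $\mathbf P\in E(H_\chi)\otimes\Q$, a number $n\in\Q_p^\times$ with
$n^2\in\Q$, and a sign $e=\pm1$ such that
\[
\log_E(P_\chi)=n\cdot\log_E(\mathbf P_{\chi^{e}}),\qquad
\log_E(P_{\chi^{-1}})=n\cdot\log_E(\mathbf P_{\chi^{-e}}).
\]
\item One has $P_\chi\neq0$ if and only if $L'(E/F,\chi,1)\neq0$.
\item Suppose that there is an even quadratic Dirichlet character $\omega$, ramified at $p$,
of conductor prime to $DM$ and with $\omega(\ell)=1$ for all primes $\ell\mid M$, such that
\begin{equation}\label{NV}\tag{NV}
L(E,\chi_2\omega,1)\cdot L(E/F,\chi\omega,1)\neq0 .
\end{equation}
Then one can take $n=1$. In particular $P_\chi$ belongs to $E(H_\chi)\otimes\Q(\chi)$.
\end{enumerate}
\end{theorem}

Here and below, a character of a subfield is viewed as a character of a larger field by
composing with the norm. No hypothesis is made on Shafarevich--Tate groups or on $E[p]$.
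Adding the case of the trivial character, which is in \cite{BD09,Mok21}, we obtain
individual Darmon points over non-abelian extensions of $\Q$.

\begin{corollary}
Suppose that $G_1^+$ has order three and that its non-trivial characters satisfy \eqref{H}
and \eqref{NV}. Then every Darmon point of conductor one attached to the even modular symbol
has a non-zero multiple which is defined over the Hilbert class field of $F$.
\end{corollary}

We describe the proof. Let $H\subseteq H_\chi$ be the cubic extension of $F$, and let
$K\subset H$ be a cubic field. The point $\mathbf P$ is built from a Heegner point on a
Shimura curve over $K$. A factorization of $p$-adic $L$-functions over $K$, in the manner of
\cite{BD09,LMH}, relates it to one Frobenius component of $P_\chi$. The other component
does not appear in the Hida family of $f$, and two further steps are needed to reach it.

The first is a formula, valid for characters of any order, for the Hessian of the $p$-adic
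$L$-function of the \emph{two}-variable Hida family over $F$ (Theorem \ref{hessian}). The
missing component is the one seen by the antiparallel weight direction. To prove this we show
that, at an exceptional zero, varying the weight and twisting by a character have the same
effect on the leading term, up to sign.

The second step takes place over $H$, which has three primes above $p$. The leading term of
the six-variable $p$-adic $L$-function of $H$ is the square of a trilinear form on three
planes. Galois symmetry forces this form to be symmetric, so it is determined by its
restriction to the weights of $F$, which is given by Darmon points. Its restriction to the
weights of $K$ is divisible by a linear form given by the Heegner point. This divisibility is
the relation we need.

Several tools come from earlier work. The twisting characters are produced by adding
auxiliary primes to the conductor, an idea used for Brumer--Stark units by Dasgupta
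\cite{Das} and Dasgupta and Kakde \cite{DK}; see also \cite{KN}. Expressing exceptional zeros
through products of local ideals follows Spie\ss\ \cite{Spi}. The formula for Heegner points
in Section \ref{sec:heegner} adapts \cite{BD07,Mok11}. The trilinear form is a logarithm of a
plectic point of Fornea and Gehrmann, as shown by Hern\'andez and Molina \cite{HM}, and
factorizations of plectic points over polyquadratic fields are studied in \cite{FG}.

\begin{remark}
Hypothesis \eqref{H} says that $\chi^3$ satisfies the sign condition recalled above and that
$L'(E/F,\chi^3,1)\neq0$. For cubic $\chi$ it depends only on $E$ and $F$. Suppose that $E$ has
analytic rank one and $a_p=1$, or analytic rank zero and $a_p=-1$. Then by \cite{FH} there are
infinitely many $F$ for which parts (1) and (2) apply to all cubic ring class characters of
conductor prime to $DN$.
\end{remark}

\begin{remark}
Under \eqref{H}, the theorem falls short of the conjecture in two respects. First, we do not
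determine $e$, so the reciprocity law is obtained only up to $\sigma\mapsto\sigma^{-1}$.
Second, we do not prove that $\omega$ always exists. Both $L$-functions in \eqref{NV} have
sign $+1$, so almost every $\omega$ is expected to work, and a given $\omega$ can be tested by
a finite computation with modular symbols.
\end{remark}

\section{Darmon points}\label{sec:darmon}

Until the end of Section \ref{sec:hessian} the order of $\chi$ is arbitrary. A character
$\nu$ of a totally real field \emph{has sign $w$} if $\nu_v(-1)=w$ at every real place. We let
$w$ be the sign of $\chi$. Let $q$ be the Tate period of $E$ and $\log_q$ the branch of the
logarithm with $\log_q(q)=0$. A bar denotes the non-trivial automorphism of $F_p$. The map
$\log_E$ is injective on $E(F_p)\otimes\Q$ and satisfies
\begin{equation}\label{frob}
\overline{\log_E(P)}=a_p\log_E(\bar P).
\end{equation}

Let $\cK\supseteq F_p$ be a sufficiently large finite extension of $\Q_p$. For a totally real
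field $B$ with set of embeddings $\Sigma_B$, we use variables
$\kappa=(\kappa_\sigma)_{\sigma\in\Sigma_B}$, which stand for the weight $k=2+2\kappa$. Put
$A_B=\cO_\cK[\![p^{-a}\kappa]\!]$, where the integer $a$ will be enlarged finitely many times,
and let $\mathcal R_B=\varinjlim_aA_B[1/p]$ be the local ring of analytic germs at $0$. A
weight is \emph{classical} if its coordinates are non-negative multiples of $(p^2-1)p^{a+1}$,
and \emph{regular} if they are moreover positive. Regular weights are Zariski dense. A weight
of a subfield of $B$ is viewed as a weight of $B$ by restricting embeddings.

\subsection{Families of modular symbols and Darmon points}
We recall some facts from \cite[\S\S1--2]{BD09} and \cite[\S2]{LMH}. For regular $\kappa$, the
member $f_k$ of the Hida family of $f$ is the $p$-stabilization of a newform $f_k^\sharp$ of
level $M$. Write $a_p(\kappa)$ for its $U_p$-eigenvalue, and $\ell^\kappa a_\ell(\kappa)$ for
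its $T_\ell$-eigenvalue when $\ell\nmid N$. Let $I_{f_k}$ and $I_{f_k^\sharp}$ be the modular
symbols of sign $w$, divided by a period $\Omega_k$.

There is a $\Gamma_0(M)$-invariant modular
symbol $\mu_*$ with values in measures on the set $(\Z_p^2)'$ of primitive vectors. Integrating
polynomials of degree $k-2$ over $\Z_p\times\Z_p^\times$ gives $\beta(k)I_{f_k}$, with
$\beta(k)\ne0$. In weight two $\mu_*$ gives $\Q$-valued measures of total mass zero on
$\mathbb P^1(\Q_p)$. After multiplying $\mu_*$ and all Darmon points by a power of $p$, we may
assume that $\mu_*$ is integral over $A_\Q$.

Fix $\delta$ with $\delta^2\equiv D\pmod{4M}$. For $c'$ prime to $DM$, we identify $G_{c'}^+$
with the set of $\Gamma_0(M)$-classes of primitive forms $Q=A_0x^2+A_1xy+A_2y^2$ of
discriminant $Dc'^2$ such that $M\mid A_0$ and $A_1\equiv\delta c'\pmod{2M}$. Let
$\tau_Q=(-A_1+c'\sqrt D)/2A_0$, let $\gamma_Q$ be the fundamental automorph of $Q$, and put
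$\mu_Q=\mu_*\{r\to\gamma_Qr\}$ for a cusp $r$. If $p\nmid c'$, the Darmon point $P_Q$
satisfies
\begin{equation}\label{logformula}
\int_{(\Z_p^2)'}\langle x-\tau_Qy\rangle^{s_1}\langle x-\bar\tau_Qy\rangle^{s_2}\,d\mu_Q
=s_1\log_E(P_Q)+s_2\overline{\log_E(P_Q)}+\cdots .
\end{equation}
Here $\langle\,\cdot\,\rangle$ is the projection to principal units, the integral is taken in
weight $2+s_1+s_2$, and the dots are terms of degree at least two. This is
\cite[Theorem 2.5]{BD09}; see also \cite[Theorem 2.3]{LMH}.

\subsection{Square root $p$-adic $L$-functions}
We need a version of the function of \cite[\S4.1]{LMH} which allows ramification at $p$. Let
$c'$ be prime to $DN$ and $Q\in G_{c'}^+$. For $v\in(\Z_p^2)'$, the restriction of $Q$ to the
lattice $\Lambda_j(v)=\Z^2\cap(\Z_pv+p^j\Z_p^2)$ defines a class in $G_{c'p^j}^+$. As $j$
grows, these classes define an element $[Q,v]$ of $G^+_{c'p^\infty}$. For a continuous
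character $\nu$ of this group with values in a profinite $A_\Q$-algebra, put
\[
\Theta_{c'}(\kappa,\nu)=\sum_{Q\in G_{c'}^+}\int_{(\Z_p^2)'}\nu^{-1}([Q,v])\,
\langle Q(v)\rangle^\kappa\,d\mu_Q(v).
\]
We omit $c'$ when it is the prime-to-$p$ part of the conductor of $\nu$. Under the map
$v=(x,y)\mapsto x-\tau_Qy$, the lattices attached to $v$ and to $v_0=(1,0)$ differ by the
idele $x-\tau_Qy\in F_p^\times$. Hence
\begin{equation}\label{localpart}
\nu^{-1}([Q,v])=\nu^{-1}([Q,v_0])\cdot\nu_p(x-\tau_Qy)^{\varepsilon},
\end{equation}
where $\varepsilon=\pm1$ depends only on the normalization of class field theory.

If $\nu$ has finite order and conductor $c_\nu$, let
$\mathbb L(f_k^\sharp,\nu)=\sum_{Q\in G_{c_\nu}^+}\nu^{-1}(Q)
I_{f_k^\sharp}\{r\to\gamma_Qr\}(Q^\kappa)$.

\begin{proposition}\label{theta}
Let $\nu$ have sign $w$ and conductor $c''p^j$, where $c'/c''$ is a product of distinct primes
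$\ell=\mathfrak l\bar{\mathfrak l}$ which split in $F$ and do not divide $c''$.
\begin{enumerate}
\item For regular $\kappa$,
\[
\Theta_{c'}(\kappa,\nu)=\beta(k)\,e_j\prod_{\ell\mid c'/c''}\ell^\kappa
\bigl(a_\ell(\kappa)-\nu(\mathfrak l)-\nu(\mathfrak l)^{-1}\bigr)\cdot\mathbb L(f_k^\sharp,\nu),
\]
where $e_0=1-p^{2\kappa}a_p(\kappa)^{-2}$ and $e_j=a_p(\kappa)^{-j}$ for $j\geq1$.
\item There are a sign $\epsilon$ and an ideal $\mathfrak M$ of norm $M$, independent of $\nu$
and $c'$, such that
$\Theta_{c'}(\kappa,\nu^{-1})=\epsilon\,\nu(\mathfrak M)\,\Theta_{c'}(\kappa,\nu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $j=0$ the factor $e_0$ comes from \cite[Proposition 2.4]{BD09}. Let $j\geq1$. By the
$U_p$-relation, the integral of $Q^\kappa$ over the $v$ with a given $\Lambda_j(v)$ is a sum of
two terms. The first is $\beta(k)a_p(\kappa)^{-j}$ times the value on $Q^\kappa$ of the symbol
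of $f_k^\sharp$ transported to $\Lambda_j(v)$. The second depends only on $\Lambda_{j-1}(v)$,
and disappears on summing against $\nu^{-1}$. The orbits of $\gamma_Q$ on the lattices
$\Lambda_j(v)$ correspond to the classes of $G^+_{c'p^j}$ above $Q$. An orbit of length $b$
contributes the period along $\{r\to\gamma_Q^br\}$, and $\gamma_Q^b$ is the fundamental
automorph of the restricted form.

It remains to remove the primes $\ell\mid c'/c''$. Restrict a form of conductor prime to
$\ell$ to the $\ell+1$ sublattices of index $\ell$. Two of them give $\ell$ times the
translates of the form by $\mathfrak l$ and $\bar{\mathfrak l}$, and the others give the
classes above it. The relation for $T_\ell$ then yields the stated factor.

For (2), the map $Q\mapsto-Q|W_M$ preserves the congruence conditions on forms. It acts on
classes by inversion, followed by translation by $\mathfrak M$ and by the class of a form
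representing $-1$; on the latter $\nu$ takes the value $w$. It multiplies all periods of
$f_k^\sharp$ by one sign. This gives (2) at each regular $\kappa$, with a sign independent of
$\nu$ and $c'$. One of the two signs occurs on a dense set of weights.
\end{proof}

For $\nu$ of sign $w$ and conductor prime to $DM$, the special value formula
\cite[Theorem 3.1]{LMH} reads
\begin{equation}\label{SV}
\mathbb L(f_k^\sharp,\nu)\,\mathbb L(f_k^\sharp,\nu^{-1})
=\pm\frac{(\kappa!)^2(Dc_\nu^2)^{\kappa+1/2}}{(2\pi i)^{2\kappa}\,\Omega_k^2}\,
L(f_k^\sharp/F,\nu,k/2),
\end{equation}
with a sign depending only on $w$. Since $f_k^\sharp$ has level $M$, the conductor $c_\nu$ may
be divisible by $p$.

\begin{remark}
The formula in \cite{LMH} has an additional factor, the square of the product of the inert
primes dividing $c_\nu$. It disappears when the local unit index at an inert prime is taken to
be $(\ell+1)\ell^{v_\ell(c_\nu)-1}$, which is its correct value. Formula \eqref{SV} agrees
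with \cite[Theorem 1.8]{CST}.
\end{remark}

\section{$p$-adic $L$-functions of totally real fields}\label{sec:Lp}

If $\chi$ has order $3$ or $6$, put $\psi=\chi^4$ and let $H$ be the cubic extension of $F$
cut out by $\psi$. It is totally real, with Galois group $S_3$ over $\Q$. Let
$\Fr\in\Gal(H_\chi/\Q)$ be the Frobenius element determined by the embedding in $\C_p$, and
let $K$ be the subfield of $H$ fixed by $\Fr$. There are three primes of $H$ above $p$, all of
degree two. There are two primes of $K$ above $p$, of degrees one and two. If $\chi$ has any
other order, put $H=F$.

In this section $B$ is a subfield of $H$, of degree $g$, and $\pi_B$ is the base change to
$B$ of the representation generated by $f$ (see \cite{JPSS} for $B=K$). It is cuspidal of
conductor $N\cO_B$. The letter $\p$ denotes a prime of $B$ above $p$. We write $\Sigma_\p$ for
the set of embeddings inducing $\p$, and put
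$\kappa_\p=(\kappa_\sigma)_{\sigma\in\Sigma_\p}$ and
$|\kappa_\p|=\sum_{\sigma\in\Sigma_\p}\kappa_\sigma$. For $z\in\cK^{\Sigma_B}$ define a
homomorphism on $B_p^\times=(B\otimes\Q_p)^\times$ by
\[
\lambda_z=\sum_{\sigma\in\Sigma_B}z_\sigma\cdot\log_q\circ\,\sigma .
\]

\subsection{Hida families}
Let $\mathcal Y$ be the Hilbert modular variety for $\PGL_2/B$ of level $\Gamma_0(N)$, viewed
as an orbifold. Let $\mathcal D$ be the local system of $A_B$-valued measures on $\cO_{B,p}$,
with the action of weight $2+2\kappa$.

\begin{lemma}\label{hida}
There is an ordinary eigenclass $\Phi_B\in H^g_c(\mathcal Y,\mathcal D)$ of sign $w$, unique
up to $\mathcal R_B^\times$, whose specialization at each classical $\kappa$ is non-zero and
belongs to a cuspidal representation $\pi_{B,\kappa}$, with $\pi_{B,0}=\pi_B$. Let
$a_\p(\kappa)\in A_B^\times$ be its $U_\p$-eigenvalue for the uniformizer $p$, and define a
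character $\alpha=\prod\alpha_\p$ of $B_p^\times$ by
$\alpha_\p(p^ju)=a_\p(\kappa)^j\langle u\rangle^{\kappa_\p}$ for units $u$.
\begin{enumerate}
\item The prime-to-$p$ conductor of $\pi_{B,\kappa}$ is $M$. If $\kappa_\p\neq0$ then
$\pi_{B,\kappa}$ is unramified at $\p$. If $\kappa_\p=0$ then its component at $\p$ is that of
$\pi_B$, and $a_\p(\kappa)=a_\p(0)=\pm1$.
\item The representations $\pi_{B,\kappa}$ and the characters $\alpha$ are compatible with
base change.
\item The linear term of $\log(\alpha/\alpha|_{\kappa=0})$ is $\lambda_\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
This is Hida theory; see \cite{Hid} and \cite[\S2]{BDJ}. After inverting $p$, ordinary
cohomology is computed by a perfect complex which specializes to classical ordinary
cohomology. The generalized eigenspace of $\pi_B$ of sign $w$ is a line in degree $g$. So the
localization of the complex at $\pi_B$ is a free module of rank one placed in degree $g$. This
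gives $\Phi_B$. It also shows that $\pi_{B,\kappa}$ is the only ordinary eigensystem of its
weight and level which is close to $\pi_B$, whence (2).

At a smaller tame level the same localization vanishes, by Nakayama's lemma. It also vanishes
at level prime to $\p$, if we fix $\kappa_\p=0$ and take ordinary parts away from $\p$. If
$\kappa_\p\ne0$, an ordinary representation with Iwahori fixed vectors at $\p$ is unramified
there. This proves (1).

For $B=\Q$, part (3) is the formula of Greenberg and Stevens \cite{GS}. For $B=H$, the linear
term of $a_\p$ involves only $\kappa_\p$, by (1). It is invariant under the decomposition
group, which exchanges the two variables. It is therefore determined by its restriction to
parallel weights, where $a_\p(\kappa)=a_p(\kappa)^2$. The other cases follow from (2).
\end{proof}

We scale $\Phi_B$ so that its specialization at $\kappa=0$ is rational, and we take $\Phi_\Q$
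to be the restriction of $\mu_*$. For $v\nmid N$ let $a_v(\kappa)$ be the $T_v$-eigenvalue, and
for classical $\kappa$ put $X_\p=p^{|\kappa_\p|}/a_\p(\kappa)$.

\subsection{Mazur--Kitagawa $p$-adic $L$-functions}
We use the period map of \cite[\S7]{BH}, with an auxiliary modulus $\m$ prime to $N$. Let
$U(\m)\subseteq\hat\cO_B^\times$ be the group of units congruent to $1$ modulo $\m$, and let
$\varpi_\m\in\prod_{v\mid\m}B_v^\times$ generate $\m$. There is a proper map
\[
\mathcal Z_\m=B^\times\backslash\A_B^\times/U(\m)\longrightarrow\mathcal Y,\qquad
t\longmapsto\smallmat t001\smallmat1{\varpi_\m^{-1}}01 .
\]
Let $R$ be a profinite $A_B$-algebra, and let $\nu$ be a continuous $R^\times$-valued idele
class character of sign $w$ and conductor dividing $\m p^\infty$. Let $h:\cO_{B,p}\to R$ be
continuous, with $h(uz)=(\alpha\nu_p)(u)h(z)$ for all units $u$. Then
$\mu\mapsto\nu(t)\int h\,d\mu$ is a morphism from the pull-back of $\mathcal D$ to the
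constant sheaf $R$ on $\mathcal Z_\m$. Applying it to $\Phi_B$ and integrating over
$\mathcal Z_\m$ gives an element $\ev(h)\in R$. Define
\[
\sL_{B,\m}(\kappa,\nu)=\nu(\varpi_\m)^{-1}\ev\bigl(\alpha\nu_p\cdot
\mathbf 1_{\cO_{B,p}^\times}\bigr)\in R .
\]
This construction commutes with change of $R$, and it introduces no denominators as $\m$
varies. We omit $\m$ when it is the prime-to-$p$ part of the conductor of $\nu$.

Let $\tau(\nu)$ be the global Gauss sum of a finite order character. Gauss sums are inductive,
up to constants depending only on the fields and on $w$; for example
$\tau(\xi)\tau(\xi\chi_D)=\pm\sqrt D\,\tau(\xi\circ\Nm_{F/\Q})$. If $\nu$ is quadratic, or is
a ring class character of $F$, its root number is $1$ \cite{FQ}. In these cases $\tau(\nu)$ is
the square root of the norm of the conductor, times a constant depending only on $B$ and $w$.
For $B=F$ the constant is $\pm1$.

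\begin{proposition}\label{MK}
In \emph{(1)--(3)}, let $\nu$ have finite order and conductor $\f\prod\p^{n_\p}$, where
$\m/\f$ is squarefree and prime to $\f$.
\begin{enumerate}
\item For classical $\kappa$ there is $C_B(\kappa)\neq0$, independent of $\nu$ and $\m$, with
\[
\sL_{B,\m}(\kappa,\nu)=C_B(\kappa)\,\tau(\nu)\prod_{\p}e_\p\prod_{v\mid\m/\f}
\bigl(a_v(\kappa)-\nu(v)-\nu(v)^{-1}\bigr)\cdot L(\pi_{B,\kappa}\otimes\nu,1/2).
\]
Here $e_\p=X_\p^{n_\p}$ if $n_\p>0$. If $n_\p=0$, then $e_\p=1-\nu(\p)^{-1}X_\p$ when
$\kappa_\p=0$, and $e_\p=(1-\nu(\p)^{-1}X_\p)(1-\nu(\p)X_\p)$ otherwise.
\item The value $\sL_{B,\m}(0,\nu)$ lies in $\Q(\nu)$ and is Galois equivariant in $\nu$.
\item There is a sign $\epsilon_B$ such that
$\sL_{B,\m}(\kappa,\nu^{-1})=\epsilon_B\,\nu(M\cO_B)^{-1}\sL_{B,\m}(\kappa,\nu)$.
\item For any $R$ and $\nu$, if $\alpha_\p\nu_\p:B_\p^\times\to R^\times$ is trivial for some
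$\p$, then $\sL_{B,\m}(\kappa,\nu)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\m=1$, part (1) is the usual interpolation formula; see \cite[\S\S7--8]{BH} and
\cite[\S\S3--4]{BDJ}. In general the period is again the Hecke integral of a factorizable
vector, and only the local integrals at $v\mid\m$ change. There the spherical Kirillov function
is multiplied by the additive character evaluated at $t/\varpi_\m$, and $U(\m)_v$ has volume
one. If $v\mid\f$, only the lowest valuation contributes, and it gives the local Gauss sum. If
$v\mid\m/\f$, write $L_v=(1-a_v\nu(v)/\Nm v+\nu(v)^2/\Nm v)^{-1}$. The local integral $L_v$ is
then replaced by
\[
\nu(v)^{-1}\bigl(-1+(\Nm v-1)(L_v-1)\bigr)=\bigl(a_v-\nu(v)-\nu(v)^{-1}\bigr)L_v .
\]

At $\kappa=0$ we have $a_\p=\pm1$, so $\sL_{B,\m}(0,\nu)$ is a finite sum of values of $\nu$
times periods of a rational cohomology class. This gives (2). At regular weights, (3) follows
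from (1) and the complex functional equation, with a sign independent of $\nu$. One of the two
signs occurs on a dense set.

For (4), write $p_\p$ for $p\in B_\p^\times$. Put $h^\flat(z)=h(z/p_\p)$ on $\p\cO_{B,p}$ and
$h^\flat=0$ elsewhere. Among the matrices $\smallmat{p_\p}b01$ defining $U_\p$, only the one
with $b=0$ produces measures whose support meets $\p\cO_{B,p}$. That matrix is diagonal, and
acts on $\mathcal Z_\m$ by translation by $p_\p$. The relation $U_\p\Phi_B=a_\p\Phi_B$
therefore gives
\[
\ev(h^\flat)=(\alpha_\p\nu_\p)(p)^{-1}\ev(h).
\]
If $\alpha_\p\nu_\p=1$, we may take for $h$ the product of $\mathbf 1_{\cO_\p}$ and of the
functions $\alpha_{\p'}\nu_{\p'}\mathbf 1_{\cO_{\p'}^\times}$ for $\p'\neq\p$. Then
$\nu(\varpi_\m)\sL_{B,\m}(\kappa,\nu)=\ev(h)-\ev(h^\flat)=0$.
\end{proof}

\subsection{Horizontal twists}
Global units prevent most characters of $B_p^\times$ from being local components of
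characters unramified outside $p$. Auxiliary primes remove this obstruction modulo $p^n$.

\begin{lemma}\label{primes}
There is a sequence of squarefree integers $m_n$, prime to $cDN$, whose prime factors split
completely in $H_\chi$, with the following properties.
\begin{enumerate}
\item The product $\prod_{\ell\mid m_n}(a_\ell(E)-2)$ tends to a non-zero limit $\cE\in\Z_p$.
\item For every $B$ and every continuous homomorphism $B_p^\times\to\Z_p$, some non-zero
integer multiple $\lambda$ of it has this property: for all $n$ there is a homomorphism
$\xi_n:B^\times\backslash\A_B^\times\to\Z/p^n\Z$, of conductor dividing $m_np^\infty$, which
restricts to $\lambda\bmod p^n$ on $B_p^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal U=\cO_{H_\chi}[1/p]^\times$, and let $\mathcal G$ be the absolute Galois group
of $H_\chi(\mu_{p^\infty})$. The Kummer map $\mathcal G\to\Hom(\mathcal U,\Z_p(1))$ has open
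image, because $H^1(H_\chi(\mu_{p^\infty})/H_\chi,\Z_p(1))$ is finite. Choose
$g_1,\dots,g_b\in\mathcal G$ whose images generate an open subgroup, of index $p^i$ say. The
curve $E$ has no complex multiplication, so by Serre's theorem the commutator subgroup of
$\mathcal G$ has open image in $\SL(T_pE)$. Modifying the $g_j$ by elements of this subgroup,
we may assume that none of them has trace $2$ on $T_pE$.

Choose primes $\mathfrak l_{n,j}$, of distinct residue characteristics $\ell_{n,j}\nmid cDN$,
whose Frobenius elements in $H_\chi(E[p^n],\mathcal U^{1/p^n})$ are the $g_j$. Put
$m_n=\prod_j\ell_{n,j}$. Then (1) holds.

On $\mathcal U$, the $p^n$-th power residue symbol at $\mathfrak l_{n,j}$ is the Kummer image
of $g_j$. Given a homomorphism on $B_p^\times$, some non-zero multiple of its restriction to
$\cO_B[1/p]^\times$ extends to $\mathcal U$. After multiplying further by $p^i$, we can cancel
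it modulo $p^n$ by a combination of these symbols. We obtain a character of
$B_p^\times\times B_\infty^\times\times\prod_{v\nmid p}\cO_v^\times$ which is trivial on
$\cO_B[1/p]^\times$. It is thus a character of a subgroup of the idele class group whose index
divides the class number $h_B$. Composing it with $t\mapsto t^{h_B}$ proves (2).
\end{proof}

We call a sequence $\xi=(\xi_n)$ as in (2) a \emph{horizontal character} with \emph{local
component} $\lambda$. A $b$-tuple $\underline\xi$ of horizontal characters defines characters
$\rho_n$ with values in $A_B[(\Z/p^n\Z)^b]^\times$. Let $\varphi$ be a character of
$\Gal(H_\chi/B)$ of sign $w$ and conductor $\f$. Lift the elements
$\sL_{B,\f m_n}(\kappa,\varphi\rho_n)$ to the compact ring $A_B[\![\Z_p^b]\!]$, and take their
limit along a non-principal ultrafilter which is fixed once and for all. The limit does not
depend on the lifts. Sending the generators of $\Z_p^b$ to $\exp(Y_1),\dots,\exp(Y_b)$, we
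obtain a power series
\[
\sL_\infty(\varphi,\underline\xi;\kappa,Y)\in\cK[\![\kappa,Y_1,\dots,Y_b]\!].
\]
Setting $Y_j=0$ amounts to omitting the $j$-th character. By Proposition \ref{MK}(1),
\begin{equation}\label{Y0}
\sL_\infty(\varphi,\underline\xi;\kappa,0)=\cE_B(\kappa)\,\sL_B(\kappa,\varphi),
\qquad\text{with }\cE_B(0)=\cE^g\neq0 .
\end{equation}

\begin{proposition}\label{symmetry}
Let $S$ be the set of $\p$ such that $\varphi(\p)=a_\p(0)$, and let $r=|S|$.
\begin{enumerate}
\item The function $\sL_B(\kappa,\varphi)$ vanishes to order at least $2r$ at $0$. Its
homogeneous part $R_{B,\varphi}$ of degree $2r$ has degree two in each $\kappa_\p$ with
$\p\in S$, and so involves no other variables.
\item If $\xi$ is a horizontal character with local component $\lambda_z\neq0$, then
\[
\sL_\infty(\varphi,\xi;0,Y)=(-1)^r\cE^gR_{B,\varphi}(z)\,Y^{2r}+O(Y^{2r+1}).
\]
\end{enumerate}
\end{proposition}

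\begin{proof}
Complete $\xi$ to a tuple whose local components $\lambda^{(j)}$ form a basis of
$\Hom_{\rm cont}(B_p^\times,\Q_p)$. Make a linear change of variables so that
$\sum_jY_j\lambda^{(j)}$ equals $\sum_\sigma Y_\sigma\log\circ\,\sigma$ on units and takes the
value $Y_\p$ at $p\in B_\p^\times$. By Lemma \ref{hida} we can write
\[
\log\bigl(a_\p(\kappa)/a_\p(0)\bigr)=\sum_{\sigma\in\Sigma_\p}\kappa_\sigma G_\sigma(\kappa),
\qquad G_\sigma(0)=\log_q(p).
\]
Let $\p\in S$. By Proposition \ref{MK}(4), the element $\sL_{B,\f m_n}(\kappa,\varphi\rho_n)$
lies in the ideal generated by the $(\alpha\varphi\rho_n)(t)-1$, where $t$ runs over a fixed
finite set of topological generators of $B_\p^\times$. By Proposition \ref{MK}(3), it also lies
in the ideal generated by the $(\alpha\varphi^{-1}\rho_n^{-1})(t)-1$. Both statements pass to
the limit, by compactness. Taking logarithms, we see that $\sL_\infty$ lies in each of the
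two ideals
\[
\Bigl(\kappa_\sigma\pm Y_\sigma\ (\sigma\in\Sigma_\p),\ \
\sum_{\sigma\in\Sigma_\p}\kappa_\sigma G_\sigma\pm Y_\p\Bigr)
=\bigl(\kappa_\sigma\pm Y_\sigma\ (\sigma\in\Sigma_\p),\ Z_\p\bigr),
\]
where $Z_\p=Y_\p-\sum_{\sigma\in\Sigma_\p}Y_\sigma G_\sigma(\kappa)$ is the same for both signs.

Now impose $Z_\p=0$ for all $\p\in S$, which eliminates these $Y_\p$. In the resulting power
series ring the $2r$ ideals are generated by disjoint sets of coordinates. Their intersection
is therefore their product. Hence $\sL_\infty$ has order at least $2r$ there, and its part of
degree $2r$ is a multilinear form in the $2r$ vectors
$(\kappa_\sigma+Y_\sigma)_{\sigma\in\Sigma_\p}$ and
$(\kappa_\sigma-Y_\sigma)_{\sigma\in\Sigma_\p}$.

The equations $Z_\p=0$ hold when $Y=0$, so \eqref{Y0} gives (1). They also hold when $\kappa=0$
and the local character is a multiple of $\lambda_z$. There the form is evaluated on the
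vectors $Yz_\p$ and $-Yz_\p$, which gives (2).
\end{proof}

\begin{corollary}\label{twist}
Let $B_0\subseteq B$, and let $\varphi_1,\dots,\varphi_b$ be characters as above. Suppose that
no $R_{B,\varphi_j}$ vanishes identically on the weights of $B_0$. Then there is a character
$\xi_0$ of $B_0$, of $p$-power order, of conductor prime to $M$ and ramified at all primes
above $p$, such that $L(E/B,\varphi_j\xi_0,1)\neq0$ for all $j$.
\end{corollary}

\begin{proof}
The weights $z$ of $B_0$ for which $\lambda_z$ is $\Z_p$-valued are Zariski dense. So there is
a horizontal character $\xi$ of $B_0$ with local component $\lambda_z$ such that all
$R_{B,\varphi_j}(z)$ are non-zero, and such that $\lambda_z(u_\p)\neq0$ for some local unit
$u_\p$ at each prime $\p\mid p$ of $B_0$. The power series
\[
\prod_j\sL_\infty(\varphi_j,\xi;0,Y)\cdot\prod_\p\bigl(\exp(Y\lambda_z(u_\p))-1\bigr)
\]
is non-zero. Hence the corresponding element of $\cO_\cK[\Z/p^n\Z]$ is non-zero for some $n$.
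Evaluate it at a character which does not kill it, and apply Proposition \ref{MK}(1).
\end{proof}

\subsection{Factorization formulas}
In each of the following formulas, $\kappa$ is a weight of the smallest field involved, and
$\xi$ is a finite order character of that field, of sign $w$ and conductor prime to $M$. The
last three concern $\chi$ of order $3$ or $6$.
\begin{align}
\sL_F(\kappa,\xi)&=\eta_1(\kappa)\,\sL_\Q(\kappa,\xi)\,\sL_\Q(\kappa,\xi\chi_D),\label{QF}\\
\sL_K(\kappa,\xi)&=\eta_2(\kappa)\,\sL_\Q(\kappa,\xi)\,\sL_F(\kappa,\xi\psi),\label{QK}\\
\sL_H(\kappa,\xi)&=\eta_3(\kappa)\,\sL_F(\kappa,\xi)\,\sL_F(\kappa,\xi\psi)\,
\sL_F(\kappa,\xi\psi^{-1}),\label{FH}\\
\sL_H(\kappa,\xi)&=\eta_4(\kappa)\,\sL_K(\kappa,\xi)\,\sL_K(\kappa,\xi\chi_D).\label{KH}
\end{align}

\begin{proposition}\label{factor}
Suppose that the left side of one of \eqref{QF}--\eqref{KH} is non-zero at $\kappa=0$ for some
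$\xi=\xi_0$. Then that formula holds for all $\xi$, with an invertible germ $\eta_i$
independent of $\xi$. If $i=1$ or $2$, then $\eta_i(0)\in\Q^\times$. The hypothesis always
holds for \eqref{QF}.
\end{proposition}

\begin{proof}
At a classical weight, the complex $L$-functions on the two sides agree, by Lemma
\ref{hida}(2) and the Artin formalism. The Gauss sums agree up to a constant. The factors
$e_\p$ agree as well, because $\psi$ is trivial at $p$, $\chi_D(p)=-1$ and
$(1-t)(1+t)=1-t^2$. So the formula holds at each classical $\kappa$ with a non-zero constant
$\eta_i(\kappa)$ independent of $\xi$.

Taking $\xi=\xi_0$ expresses these constants as values
of a quotient of two invertible germs. For $i=1,2$, replacing $\xi_0$ by a Galois conjugate
does not change this quotient, and neither does replacing $\psi$ by $\psi^{-1}$. So
$\eta_i(0)$ is rational, by Proposition \ref{MK}(2).

Finally, fix a prime $\ell\nmid DN$. By \cite{Roh}, all but finitely many Dirichlet characters
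$\xi_0$ of $\ell$-power conductor satisfy $L(E/F,\xi_0,1)\neq0$. All but finitely many also
satisfy $\xi_0(p)^2\neq1$.
\end{proof}

\section{The $p$-adic $L$-function of the real quadratic field}\label{sec:hessian}

Write the weights of $F$ as $(x+y,x-y)$. We have $\chi(p\cO_F)=1=a_{p\cO_F}(0)$, so
$R_{F,\chi}$ is a quadratic form in $x$ and $y$. Put
\[
s_\chi=\sum_{Q\in G_c^+}\chi^{-1}(Q)\bigl(\log_E P_Q+\overline{\log_E P_Q}\bigr),\qquad
d_\chi=\sum_{Q\in G_c^+}\chi^{-1}(Q)\bigl(\log_E P_Q-\overline{\log_E P_Q}\bigr),
\]
so that $2\log_E(P_\chi)=s_\chi+d_\chi$. With the notation of Proposition \ref{theta}, put
$\zeta=\epsilon\chi(\mathfrak M)$.

\begin{lemma}\label{square}
There is an invertible germ $\eta$, with $\eta(0)\in\Q^\times$, such that for all $c'$ and
$\nu$ as in Proposition \ref{theta}
\[
\Theta_{c'}(\kappa,\nu)\,\Theta_{c'}(\kappa,\nu^{-1})
=\eta(\kappa)\,\langle c'\rangle^{2\kappa}\,\sL_{F,c'}\bigl((\kappa,\kappa),\nu\bigr).
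\]
\end{lemma}

\begin{proof}
The constant $C_\Q(\kappa)$ is a fixed rational multiple of
$\beta(k)\kappa!/\bigl((2\pi i)^\kappa\Omega_k\bigr)$; see \cite[\S4.2]{LMH}. Over $F$ we have
$X_p=p^{2\kappa}a_p(\kappa)^{-2}$ and $\tau(\nu)=\pm c_\nu$. Compare Proposition \ref{theta}(1)
and \eqref{SV} with Proposition \ref{MK}(1). This gives the identity at regular weights, with
$\eta(\kappa)$ a fixed rational multiple of $D^{\kappa+1/2}C_\Q(\kappa)^2/C_F(\kappa,\kappa)$.
The latter equals $\pm D^\kappa/\eta_1(\kappa)$, and we conclude by Proposition \ref{factor}.
\end{proof}

\begin{theorem}\label{hessian}
For every primitive character $\chi$ of $G_c^+$, with $c$ prime to $DN$, we have
$s_{\chi^{-1}}=\zeta s_\chi$, $d_{\chi^{-1}}=-\zeta d_\chi$ and
\[
\eta(0)\,R_{F,\chi}=\zeta\,\bigl(s_\chi^2x^2-d_\chi^2y^2\bigr).
\]
\end{theorem}

\begin{proof}
Subtracting from a suitable horizontal character of $F$ its conjugate over $\Q$, we obtain a
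horizontal character $\xi$ made of ring class characters, with local component
$\lambda_{(z,-z)}$ for some $z\neq0$. Let $\Theta_\infty(\chi;\kappa,Y)$ be the limit of the
$\Theta_{cm_n}(\kappa,\chi\rho_n)$, formed as before. By \eqref{localpart}, a lift of
$\Theta_{cm_n}(\kappa,\chi\rho_n)$ is
\[
\sum_{Q\in G^+_{cm_n}}\chi^{-1}(Q)\,U_Q\int_{(\Z_p^2)'}
\langle v_1-\tau_Qv_2\rangle^{\kappa+\varepsilon zY}
\langle v_1-\bar\tau_Qv_2\rangle^{\kappa-\varepsilon zY}\,d\mu_Q(v),
\]
where the power series $U_Q$ have constant term $1$. Formula \eqref{logformula} gives its
linear term. The Hecke relation used in Proposition \ref{theta}, applied to
\eqref{logformula}, shows that
\[
\sum_{Q\in G^+_{cm_n}}\chi^{-1}(Q)P_Q=\prod_{\ell\mid m_n}(a_\ell(E)-2)\cdot P_\chi .
\]
Passing to the limit, we find
\begin{equation}\label{linear}
\Theta_\infty(\chi;\kappa,Y)=\cE\,(s_\chi\kappa+\varepsilon z\,d_\chi Y)+\cdots .
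\end{equation}
By Proposition \ref{theta}(2), $\Theta_\infty(\chi^{-1};\kappa,-Y)$ is
$\Theta_\infty(\chi;\kappa,Y)$ times a series with constant term $\zeta$. This proves the
first two assertions.

By Lemma \ref{square}, the quadratic term of
$\eta(0)\sL_\infty(\chi,\xi;(\kappa,\kappa),Y)$ is $\zeta$ times the square of the linear form
in \eqref{linear}. Setting $Y=0$ and using \eqref{Y0}, we see that the coefficient of $x^2$ in
$\eta(0)R_{F,\chi}$ is $\zeta s_\chi^2$. Setting $\kappa=0$ and using Proposition
\ref{symmetry}(2), we see that the coefficient of $y^2$ is $-\zeta d_\chi^2$.

It remains to show that $R_{F,\chi}$ is even in $y$. Let $\iota$ be the non-trivial
automorphism of $F$. By the uniqueness of $\Phi_F$, there is an invertible germ $u$ such that
$\sL_F(\iota\kappa,\nu\circ\iota)=u(\kappa)\sL_F(\kappa,\nu)$ for all $\nu$. Take for $\nu$ a
Dirichlet character with $\sL_F(0,\nu)\neq0$. This gives $u(0)=1$, and together with
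\eqref{QF} it gives $\epsilon_F=\epsilon_\Q^2\chi_D(M)=1$. Since $\chi\circ\iota=\chi^{-1}$
and $\chi(M\cO_F)=1$, we conclude that
$\sL_F(\iota\kappa,\chi)=u(\kappa)\sL_F(\kappa,\chi)$.
\end{proof}

\section{Heegner points over totally real fields}\label{sec:heegner}

From now on $\chi$ has order $3$ or $6$ and satisfies \eqref{H}. Let $B$ be $\Q$, $F$, $K$ or
$H$, let $\varphi=\chi_2\circ\Nm_{B/\Q}$, and let $B_\varphi$ be the field cut out by
$\varphi$. The set $S$ of Proposition \ref{symmetry} consists of the primes of degree two
above $p$, so $r=0,1,1,3$ in the four cases. Let $S'$ be the set of primes of degree one above
$p$; note that $g+|S'|$ is even. The root number of $L(E/B,\varphi,s)$ is $(-1)^r$. Indeed,
$L(E,\chi_2,s)$ has sign $+1$, and ring class twists over $F$ of conductor prime to $N$ have
sign $-1$.

A \emph{companion} of $\varphi$ is a quadratic character $\varphi'$ of $B$ which agrees with
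$\varphi$ at the places dividing $M\infty$, is ramified at all $\p\mid p$, and satisfies
$L(E/B,\varphi',1)\neq0$. For such a character $\sL_B(0,\varphi')\in\Q^\times$. The local
conditions multiply the root number by $(-1)^r$, so companions exist by
\cite[Theorem B]{FH}. That theorem provides quadratic twists with non-zero central value and
prescribed components at finitely many places, whenever the resulting root number is $+1$.

\begin{theorem}\label{heegner}
For every companion $\varphi'$ there is a multilinear form $T_B$ in the vectors $\kappa_\p$,
$\p\in S$, such that
\[
R_{B,\varphi}=a_p^{|S'|}\,\sL_B(0,\varphi')\cdot T_B^2 .
\]
If $r=0$, then $T_B\in\Q$. If $r=1$, let $j:B_\varphi\to F_p$ be an embedding inducing the
prime in $S$. Then
\[
T_B=\kappa_j\log_E(j\mathbf P_B)+\kappa_{\bar\jmath}\,\overline{\log_E(j\mathbf P_B)}
\]
for a point $\mathbf P_B\in(E(B_\varphi)\otimes\Q)^\varphi$, which is non-zero if and only if
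$L'(E/B,\varphi,1)\neq0$.
\end{theorem}

\begin{proof}
\emph{Step 1: two CM extensions.}
Choose a quadratic character $\varphi_0$ of sign $-w$ which agrees with $\varphi$ at the primes
dividing $M$, is unramified at the primes where $\varphi$ or $\varphi'$ ramifies, and satisfies
$\varphi_0(\p)=-\varphi(\p)$ for all $\p\mid p$. Its root number differs from that of $\varphi$
by $(-1)^{g+r+|S'|}$, and so equals $+1$. We may thus assume that $L(E/B,\varphi_0,1)\neq0$.

For $\nu\in\{\varphi,\varphi'\}$, let $B'_\nu=B(\sqrt{\delta_\nu})$ be the CM field cut out by
$\nu\varphi_0$, and $\mathfrak d_\nu$ its relative discriminant. The primes dividing $M$ split
in $B_\nu'$. The primes above $p$ are inert in $B'_\varphi$ and ramified in $B'_{\varphi'}$.
We choose $\delta_\varphi$ to be a unit, and $\delta_{\varphi'}$ a uniformizer, at each
$\p\in S$. The character $\nu\circ\Nm=\varphi_0\circ\Nm$ of $B'_\nu$ is unramified.

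Let $\cB$ be the quaternion algebra over $B$ ramified at the real places and at $S'$. Fix an
Eichler order of level $M$, and identify its completion at each $\p\in S$ with
$\mathrm M_2(\cO_\p)$. Embed $B_\nu'$ in $\cB$ so that its integers preserve $\cO_\p^2$ for
$\p\in S$. Let $\hat\cB^{S}$ be the finite adeles of $\cB$ away from $S$. Choose
$b_\nu\in\hat\cB^{S,\times}$ such that, away from $S$, the conjugate of the Eichler order by
$b_\nu$ contains the integers of $B'_\nu$.

\emph{Step 2: the quaternionic family.}
We restrict to weights with $\kappa_\p=0$ for $\p\in S'$. By Proposition \ref{symmetry}(1) this
does not affect $R_{B,\varphi}$. Let $\mathcal I$ be the module of continuous functions $h$ on
$\prod_{\p\in S}(B_\p^2\smallsetminus0)$, with values in the corresponding quotient of $A_B$,
such that $h(tv)=\alpha(t)^2h(v)$. It carries the action
$(\gamma h)(v)=\alpha(\det\gamma)h(\gamma^{-1}v)$.

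The proof of Lemma \ref{hida} and the
Jacquet--Langlands correspondence give a measure-valued eigenform on $\cB$ with the
eigenvalues of $\Phi_B$, which we scale to be rational at $\kappa=0$. As in \cite[\S2]{BD07},
the $U_\p$-relations extend it to a function $\Psi$ from $\hat\cB^{S,\times}$ to the dual of
$\mathcal I$, with
\[
\Psi(\gamma b)(\gamma h)=\Psi(b)(h)\qquad(\gamma\in\cB^\times).
\]
At a classical weight, the restriction of $\Psi$ to locally polynomial functions realizes the
transfer of $\pi_{B,\kappa}$ to $\cB$. If $\kappa_\p=0$ for some $\p\in S$, then $\alpha_\p=1$
and the component at $\p$ is the Steinberg representation. In that case $\Psi$ kills the
functions which are constant in the variable at $\p$.

On $B_\p^2$ consider the form $Q_\nu(v)=\det(v,\sqrt{\delta_\nu}\,v)$. It is a unit times the
norm form of the local ring of integers of $B'_\nu$. The function
$h_\nu=\prod_{\p\in S}(\alpha_\p\varphi_{0,\p})\circ Q_\nu$ belongs to $\mathcal I$, and the
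local tori act on it through $\varphi_0\circ\Nm$. For $h\in\mathcal I$ fixed by the local
units of $B_\nu'$, put
\[
\mathcal P_\nu(h)=\sum_t\varphi_0(\Nm t)\,\Psi(t^Sb_\nu)(t_Sh),
\]
where $t$ runs over ideles representing the class group of $B'_\nu$ modulo the image of the
class group of $B$. Put $\vartheta_\nu(\kappa)=\mathcal P_\nu(h_\nu)$.

The values of $Q_\varphi$ have even valuation. So when $\kappa_\p=0$, the function $h_\varphi$
is constant in the variable at $\p$, and $\vartheta_\varphi$ vanishes. It follows that
$\vartheta_\varphi$ has order at least $r$, and that its part of degree $r$ is multilinear in
the $\kappa_\p$.

\emph{Step 3: Waldspurger's formula.}
Let $\kappa$ be classical, with $\kappa_\p\neq0$ for all $\p\in S$. Let $h_\nu^\circ$ be the
function in the specialization of $\mathcal I$ which equals $Q_\nu^\kappa$ on primitive
vectors. It gives the Gross--Prasad test vector, and the self-pairing of this vector is
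$\delta_\nu^\kappa$ times a constant independent of $\nu$. In our situation the explicit
Waldspurger formula \cite[Theorem 1.8]{CST} states that
\begin{equation}\label{wald}
L(\pi_{B,\kappa}\otimes\nu,1/2)\,L(\pi_{B,\kappa}\otimes\varphi_0,1/2)
=C'(\kappa)\,\frac{2^{-i_\nu}}{u_\nu^2\sqrt{\Nm\mathfrak d_\nu}}\cdot
\frac{\mathcal P_\nu(h_\nu^\circ)^2}{\delta_\nu^\kappa}.
\end{equation}
Here $C'(\kappa)\neq0$ is independent of $\nu$, and $u_\nu$ is a positive integer independent
of $\kappa$. The exponent $i_\nu$ counts the primes dividing both $\mathfrak d_\nu$ and the
conductor of $\pi_{B,\kappa}$, so $i_\varphi=0$ and $i_{\varphi'}=|S'|$. At $\kappa=0$ the
image of $h_{\varphi'}$ in the Steinberg representation is the non-zero eigenvector for the
torus, and the same theorem shows that the rational number $\vartheta_{\varphi'}(0)$ is
non-zero.

Clearly $h_\varphi^\circ=h_\varphi$. For $\varphi'$ we work at one prime $\p\in S$. On a
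primitive vector, $Q_{\varphi'}$ has valuation $0$ or $1$, and
$h_{\varphi'}/h_{\varphi'}^\circ$ equals $1$ or $-X_\p^{-1}$ accordingly. Hence
\[
h_{\varphi'}^\circ=\tfrac12(1-X_\p)\,h_{\varphi'}+\tfrac12(1+X_\p)\,\alpha_\p\circ Q_{\varphi'} .
\]
The last function is invariant under the local torus, on which $\varphi_0\circ\Nm$ is
non-trivial. It is therefore killed by $\mathcal P_{\varphi'}$, and
$\mathcal P_{\varphi'}(h_{\varphi'}^\circ)
=\vartheta_{\varphi'}(\kappa)\prod_{\p\in S}(1-X_\p)/2$. In particular, both sides of
\eqref{wald} are non-zero for $\nu=\varphi'$ and $\kappa$ near $0$.

On the other hand, Proposition \ref{MK}(1) gives
\[
\frac{\sL_B(\kappa,\varphi)}{\sL_B(\kappa,\varphi')}
=\sqrt{\frac{\Nm\mathfrak d_\varphi}{\Nm\mathfrak d_{\varphi'}}}\;(2a_p)^{|S'|}
\prod_{\p\in S}\frac{(1-X_\p)^2}{X_\p}\cdot
\frac{L(\pi_{B,\kappa}\otimes\varphi,1/2)}{L(\pi_{B,\kappa}\otimes\varphi',1/2)} .
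\]
The quantity $U(\kappa)=(\delta_{\varphi'}/\delta_\varphi)^\kappa\prod_{\p\in S}X_\p^{-1}$ is
analytic, with $U(0)=1$. Inserting \eqref{wald}, we obtain
\[
\frac{\sL_B(\kappa,\varphi)}{\sL_B(\kappa,\varphi')}
=a_p^{|S'|}\,U(\kappa)\left(2^{r+|S'|}\,\frac{u_{\varphi'}}{u_\varphi}\cdot
\frac{\vartheta_\varphi(\kappa)}{\vartheta_{\varphi'}(\kappa)}\right)^2
\]
on a dense set of weights, and hence as germs. This proves the first two assertions, with
$T_B$ a non-zero rational multiple of the part of degree $r$ of $\vartheta_\varphi$.

\emph{Step 4: the case $r=1$.}
Let $S=\{\p\}$ and $B'=B'_\varphi$. For $\tau\in B'_\p\smallsetminus B_\p$ put
$h_\tau(v)=\alpha_\p(\Nm(v_1-\tau v_2))$. The series $\Psi(b)(h_\tau)$ has no constant term;
call its linear term $G(\tau,b)$. The function $\gamma h_\tau$ is $h_{\gamma\tau}$ times a
series with constant term $1$. Hence $G(\gamma\tau,\gamma b)=G(\tau,b)$ for
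$\gamma\in\cB^\times$. Moreover $G$ has the Hecke eigenvalues of $\pi_B$. Let $\mu_b$ be the
measure on $\mathbb P^1(B_\p)$ given by $\Psi(b)$ at $\kappa=0$. By Lemma \ref{hida}(3),
\begin{equation}\label{primitive}
G(\tau_1,b)-G(\tau_2,b)=\int_{\mathbb P^1(B_\p)}
\lambda_\kappa\Bigl(\Nm\,\frac{t-\tau_1}{t-\tau_2}\Bigr)\,d\mu_b(t).
\end{equation}
The linear term of $\vartheta_\varphi$ is the value of $G$ on the divisor
$\Delta=\sum_t\varphi_0(\Nm t)\,(\tau,t^Sb_\varphi)$, where $\tau$ is a fixed point of
$B'^\times$.

Consider the Shimura curve over $B$ of discriminant $p\cO_B$ and level $M$. Let $X$ be its
quotient by the centre and by the Atkin--Lehner involution at $\p$. By the theorem of
\v Cerednik and Drinfeld, $X$ is uniformized at $\p$ by the pairs $(\tau,b)$ modulo
$\cB^\times$, the level and the centre. Under this uniformization $\Delta$ is the Heegner
divisor attached to $B'$ and $\varphi\circ\Nm$; see \cite[\S4]{Mok11}. Since $E$ has split
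multiplicative reduction at $\p$, it is a quotient of the Jacobian of $X$.

Apply $T_v-\Nm v-1$ to $\Delta$, for a narrowly principal prime $v\nmid N$. This multiplies
$G(\Delta)$ by a non-zero integer, and gives a divisor of degree zero on each component. Its
image in $E$ is a Heegner point $P\in(E(B'B_\varphi)\otimes\Q)^{\varphi\circ\Nm}$. By the
theorem of Manin and Drinfeld, the Tate parameter of $P$ is the multiplicative integral of
this divisor against a non-zero rational multiple of $(\mu_b)$. Let $P^*$ be the conjugate of
$P$ over $B_\varphi$. The prime $\p$ splits in $B_\varphi$ and is inert in $B'$. So the local
norm in \eqref{primitive} corresponds to the global trace $P+P^*$. This proves the formula for
$T_B$, with $\mathbf P_B$ a non-zero rational multiple of $P+P^*$.

The point $P-P^*$ lies in the $\varphi_0$-part of the Mordell--Weil group. Since
$L(E/B,\varphi_0,1)\neq0$, this part is finite by \cite[Theorem A]{Zha}. So $P+P^*=2P$. By the
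Gross--Zagier formula \cite[Theorem 1.5]{CST}, $P\neq0$ if and only if
$L'(E/B,\varphi,1)L(E/B,\varphi_0,1)\neq0$.
\end{proof}

\section{The main result}

We now prove Theorem \ref{main}. The symbol $\doteq$ denotes equality up to a non-zero
constant. By \eqref{H} and Kolyvagin's theorem, the twist of $E$ by $\chi_2$ has finitely many
rational points.

\subsection{The Heegner points over $F$ and $K$}
By \eqref{H}, the point $\mathbf P_F$ is non-zero, and it lies in the $\chi_1$-eigenspace for
$\Gal(\bar\Q/\Q)$. Since $\chi_1(p)=a_p$, its logarithm lies in $\Q_p$, by \eqref{frob}. Thus
\begin{equation}\label{RF}
R_{F,\chi^3}\doteq x^2 .
\end{equation}
Lemma \ref{square} now shows that $\Theta(\kappa,\chi^3)\neq0$. So
$\zeta^3=\epsilon\chi^3(\mathfrak M)=1$, by Proposition \ref{theta}(2). Put $s=\zeta^2s_\chi$
and $d=\zeta^2d_\chi$. Theorem \ref{hessian} becomes
\begin{gather}
2\zeta^2\log_E(P_\chi)=s+d,\qquad 2\zeta^{-2}\log_E(P_{\chi^{-1}})=s-d,\label{sd}\\
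\eta(0)R_{F,\chi}=\eta(0)R_{F,\chi^{-1}}=s^2x^2-d^2y^2 .\label{Rchi}
\end{gather}
In particular, $P_\chi=0$ if and only if $s=d=0$.

Let $\sigma\in\Gal(H_\chi/F)$ have order three, and put $z_i=\log_E(\sigma^i\mathbf P_K)$ for
$i\in\Z/3\Z$. The point $(1+\sigma+\sigma^2)\mathbf P_K$ lies in the $\chi_2$-eigenspace for
$\Gal(\bar\Q/\Q)$, so it is zero. Moreover $\Fr\,\mathbf P_K=-a_p\mathbf P_K$. Hence
\[
z_0+z_1+z_2=0,\qquad\bar z_i=-z_{-i}.
\]
Define
\[
s_K=z_1+\bar z_1=z_1-z_2,\qquad d_K=z_1-\bar z_1=-z_0 .
\]
If $\mathbf P_K\neq0$, then $d_K\neq0$. Also $s_K\neq0$, since otherwise $\mathbf P_K$ would
be fixed by $\sigma$ and have trace zero. From
$L(E/K,\chi_2,\cdot)=L(E,\chi_2,\cdot)L(E/F,\chi,\cdot)$ we get
\begin{equation}\label{GZ}
\mathbf P_K\neq0\iff L'(E/F,\chi,1)\neq0 .
\end{equation}

Identify $\Sigma_H$ with $\Gal(H/\Q)$, and write $\kappa_{\sigma^i}=x_i+y_i$ and
$\kappa_{\Fr\,\sigma^i}=x_i-y_i$. The three pairs $(x_i,y_i)$ belong to the three primes of $H$
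above $p$, and $\sigma$ permutes them cyclically. The weights of $F$ are those for which the
three pairs are equal. Since $\sigma^i\Fr=\Fr\,\sigma^{-i}$, the weights of $K$ are those for
which the pairs have the form
\begin{equation}\label{Kweights}
(x_0,0),\qquad(x,y),\qquad(x,-y).
\end{equation}
Theorem \ref{heegner}, with $j=\sigma$, gives
\begin{equation}\label{RK}
R_{K,\chi_2}=a_p\,\sL_K(0,\varphi')\,(s_Kx+d_Ky)^2 .
\end{equation}

\subsection{Comparison of Darmon points and Heegner points}

\begin{proposition}\label{plus}
If $\mathbf P_K\neq0$, then $(s/s_K)^2\in\Q^\times$. If moreover \eqref{NV} holds and
$\mathbf P_K$ is defined using the companion $\chi_2\omega$, then $s/s_K\in\Q^\times$.
\end{proposition}

\begin{proof}
Since $s_K\neq0$, the form \eqref{RK} is non-zero on parallel weights. By Corollary
\ref{twist} and Proposition \ref{factor}, formula \eqref{QK} holds. Take $\xi=\chi_2$, so that
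$\xi\psi=\chi$, and compare quadratic terms:
\begin{equation}\label{compare}
a_p\,\sL_K(0,\varphi')\,s_K^2=\frac{\eta_2(0)}{\eta(0)}\,\sL_\Q(0,\chi_2)\,s^2 .
\end{equation}
All the coefficients are non-zero rational numbers, which proves the first claim.

Assume \eqref{NV}. Then $\chi_2\omega$ is a companion both over $K$ and over $\Q$. Formula
\eqref{QK} for $\xi=\chi_2\omega$ and Lemma \ref{square} give
\[
\sL_K(0,\chi_2\omega)=\frac{\eta_2(0)}{\eta(0)}\,\sL_\Q(0,\chi_2\omega)\,
\Theta(0,\chi\omega)\,\Theta(0,\chi^{-1}\omega).
\]
The last two factors are conjugate elements of $\Q(\chi)$, and their ratio is $\zeta$ by
Proposition \ref{theta}(2). So $\theta=\zeta^2\Theta(0,\chi\omega)$ is rational, and the
product of the two factors is $\theta^2$. By Theorem \ref{heegner} we also have
$\sL_\Q(0,\chi_2)=a_p\sL_\Q(0,\chi_2\omega)T_\Q^2$. Substituting in \eqref{compare} gives
$\theta^2s_K^2=T_\Q^2s^2$.
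\end{proof}

\begin{proposition}\label{minus}
If $P_\chi\neq0$, then $\mathbf P_K\neq0$ and $d^2s_K^2=-3s^2d_K^2$.
\end{proposition}

\begin{proof}
By \eqref{RF} and \eqref{Rchi}, the forms $R_{F,\nu}$ are non-zero for
$\nu=\chi^3,\chi,\chi^{-1}$. By Corollary \ref{twist} and Proposition \ref{factor}, formula
\eqref{FH} holds. Take $\xi=\chi^3$ and compare the terms of degree six. On the weights of $F$
we obtain
\begin{equation}\label{diag}
T_H\doteq x\,(s^2x^2-d^2y^2).
\end{equation}

By the uniqueness of $\Phi_H$, the action of $\sigma$ on weights multiplies
$\sL_H(\kappa,\chi_2)$ by an invertible germ. So it multiplies $T_H$ by a constant. This
constant is $1$, because $\sigma$ fixes the weights of $F$ and \eqref{diag} is non-zero. Now the
cyclic group and the symmetric group on three letters have the same orbits on $\{x,y\}^3$.
Hence the trilinear form $T_H$ is symmetric, and it is the polarization of \eqref{diag}:
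\[
T_H\doteq 3s^2\,x_0x_1x_2-d^2\,(x_0y_1y_2+y_0x_1y_2+y_0y_1x_2).
\]
On the weights \eqref{Kweights} of $K$ this becomes
\[
T_H\doteq x_0\,(3s^2x^2+d^2y^2),
\]
which is non-zero. By Corollary \ref{twist} and Proposition \ref{factor} again, formula
\eqref{KH} holds. So the product $\sL_K(\kappa,\chi_1)\sL_K(\kappa,\chi_2)$ has order exactly
six.

For $\chi_1$, both primes of $K$ above $p$ lie in the set $S$ of Proposition
\ref{symmetry}. The two factors therefore have orders at least four and two, and
\[
R_{K,\chi_1}\cdot R_{K,\chi_2}\doteq x_0^2\,(3s^2x^2+d^2y^2)^2 .
\]
By \eqref{RK}, it follows that $\mathbf P_K\neq0$ and that $s_Kx+d_Ky$ divides
$3s^2x^2+d^2y^2$. Evaluating at $(x,y)=(d_K,-s_K)$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If \eqref{NV} holds, we define $\mathbf P_K$ using the companion $\chi_2\omega$. By
Propositions \ref{plus} and \ref{minus}, $P_\chi\neq0$ if and only if $\mathbf P_K\neq0$.
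Together with \eqref{GZ} this proves (2). If $P_\chi=0$, we take $\mathbf P=0$ and $n=1$.

Suppose that $P_\chi\ne0$. Put $\mathbf P'=\sigma\mathbf P_K-\sigma^2\mathbf P_K$ and
$w_i=\log_E(\sigma^i\mathbf P')=z_{i+1}-z_{i+2}$. Then
\[
w_0=s_K,\qquad w_1+w_2=-s_K,\qquad w_1-w_2=-3z_0=3d_K .
\]
Let $W_\pm=\sum_i\chi(\sigma)^{\mp i}w_i$. For the square root
$\sqrt{-3}=\chi(\sigma)^{-1}-\chi(\sigma)$, we find
\[
W_\pm=\tfrac32\bigl(s_K\pm\sqrt{-3}\,d_K\bigr).
\]
If $\chi$ has order six, the element of order two in $\Gal(H_\chi/F)$ acts on $\mathbf P'$
through $\chi$. So in both cases
$\log_E(\mathbf P'_{\chi^{\pm1}})=[H_\chi:H]\,W_\pm$.

Put $n=s/(3s_K)$. By Proposition \ref{minus} there is a sign $e$ such that
$d=3en\sqrt{-3}\,d_K$. Then \eqref{sd} gives
\[
\log_E(P_\chi)=\zeta\,nW_e,\qquad\log_E(P_{\chi^{-1}})=\zeta^{-1}nW_{-e}.
\]
Choose $i$ with $\chi(\sigma)^{ei}=\zeta$, and put
$\mathbf P=[H_\chi:H]^{-1}\sigma^i\mathbf P'$. The two identities in (1) follow.

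We have $n^2\in\Q^\times$ by Proposition \ref{plus}. The number
$2s=\zeta^2s_\chi+\zeta^{-2}s_{\chi^{-1}}$ is a rational combination of traces from $F_p$ to
$\Q_p$, and $s_K$ is such a trace. So $n\in\Q_p^\times$, which completes the proof of (1).

Under \eqref{NV}, Proposition \ref{plus} shows that $n$ is rational, and we absorb it into
$\mathbf P$. Since $\log_E$ is injective on $E(F_p)\otimes\Q$, the two identities then say that
$P_\chi=\mathbf P_{\chi^e}$ in $E(F_p)\otimes\Q(\chi)$. This proves (3).
\end{proof}

\end{document}
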